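\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathcal N}
\newcommand{\RCD}{\mathrm{RCD}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pr}{pr}

\title{Equivariant fibrations and nilpotent covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an Alexandrov space of curvature at least $-1$ and diameter at most $D$ that satisfies $\RCD(-\epsilon(N,D),N)$. We prove that its universal cover fibers over a nilpotent Lie group, equivariantly under the whole fundamental group, with compact simply connected fiber. Neither regularity of $X$ nor a condition on torsion is assumed.

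It follows that $X$ has a smallest cover fibering over a nilmanifold with fibers of finite fundamental group. Its degree is at most the largest order of a finite subgroup of $\mathrm{GL}_k(\Z)$, where $k$ is the Hirsch rank of $\pi_1(X)$. This bound is attained for every $k$.

We also show that an almost nonnegatively curved $n$-manifold, or Alexandrov space, has a cover of degree at most $C(n)$ that is a nilpotent space. This answers a question of Kapovitch, Petrunin and Tuschmann.
\end{abstract}
\maketitle

\section{Introduction}
We consider manifolds and singular spaces that have almost nonnegative Ricci curvature together with a fixed lower bound on sectional curvature.

By Cheeger and Gromoll \cite{CG}, a closed manifold of nonnegative Ricci curvature is finitely covered by a bundle over a torus. Fukaya and Yamaguchi \cite{FY} conjectured an analogue for almost nonnegative Ricci curvature, with a nilmanifold as base. The fundamental group is indeed virtually nilpotent \cite{KW}, but the fibration need not exist \cite{An}. It does exist under almost nonnegative sectional curvature, by Kapovitch, Petrunin and Tuschmann \cite{KPT}.

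Two recent papers treat closed $n$-manifolds satisfying the intermediate condition
\begin{equation}\label{eq:main}
\diam(M)\le D,\qquad \sec_M\ge-1,\qquad \operatorname{Ric}_M\ge-\epsilon(n,D).
\end{equation}
Huang, Huang, Wang and Zhu \cite{HHWZ} showed that $M$ fibers over the torus of dimension $b_1(M)$, and asked for a nonsmooth version. Wang \cite[Theorem~1.1]{Wang} showed that a cover of degree at most some $C(n)$ fibers over a nilmanifold with fibers of finite fundamental group. He also showed that $M$ fibers over an infranilmanifold if $\pi_1(M)$ is torsion-free. His Theorem~A extends both statements to $\RCD$ spaces with Alexandrov curvature at least $-1$, provided every point is almost regular. That proviso excludes boundary and all topological singularities.

Our first result identifies the best cover and the best bound. Let $m(k)$ be the largest order of a finite subgroup of $\mathrm{GL}_k(\Z)$. Thus $m(1)=2$, $m(2)=12$, and $m(k)=2^kk!$ for large $k$ \cite{Fr}. A space with finite fundamental group is always understood to be connected.

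\begin{theorem}\label{thm:smooth}
Given $n$ and $D$, there is $\epsilon(n,D)>0$ for which the following holds. Let $M$ satisfy \eqref{eq:main}, and let $k$ be the Hirsch rank of $\pi_1(M)$. Among the finite covers of $M$ that fiber over a nilmanifold with fibers of finite fundamental group, there is one that is covered by all the others. Its degree is at most $m(k)$, and this bound is sharp for every $k$.

The manifold $M$ itself fibers over an infranilmanifold with such fibers if and only if the elements of finite order in $\pi_1(M)$ form a subgroup.
\end{theorem}

This is the smooth case of the next theorem, which needs no regularity and allows boundary. Let $\N$ be a simply connected nilpotent Lie group. A subgroup $\Lambda\le\N\rtimes\Aut(\N)$ is \emph{almost crystallographic} if $\Lambda\cap\N$ is a lattice in $\N$ and has finite index in $\Lambda$.

\begin{thmA}
Given $N\ge1$ and $D>0$, there is $\epsilon=\epsilon(N,D)>0$ for which the following holds. Let $X$ be an Alexandrov space with curvature at least $-1$ and $\diam X\le D$ that is an $\RCD(-\epsilon,N)$ space for some measure. Let $k$ be the Hirsch rank of $G=\pi_1(X)$.

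Then there are a simply connected nilpotent Lie group $\N$ of dimension $k$, a homomorphism $\rho:G\to\N\rtimes\Aut(\N)$ with finite kernel $H$ and almost crystallographic image, and a $\rho$-equivariant fiber bundle map
\[
f:\widetilde X\longrightarrow\N
\]
whose fiber $F$ is compact and simply connected. Moreover:
\begin{enumerate}
\item The cover $\hat X=\widetilde X/\rho^{-1}(\N)$ has degree at most $m(k)$ and is a fiber bundle over a nilmanifold with fiber $F/H$. Every finite cover of $X$ that fibers over a nilmanifold with fibers of finite fundamental group covers $\hat X$.
\item $X$ is a fiber bundle over an infranilmanifold with fibers of finite fundamental group if and only if the elements of finite order in $G$ form a subgroup.
\item $X$ is a fiber bundle over the torus of dimension $b_1(X)$.
\end{enumerate}
If $X$ is a closed Riemannian manifold, the bundles constructed are smooth.
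\end{thmA}

We next turn to homotopy types. A connected space is \emph{nilpotent} if its fundamental group is nilpotent and acts nilpotently on the higher homotopy groups. By \cite[Theorem~A]{KPT}, an almost nonnegatively curved manifold has a finite nilpotent cover. Immediately after that theorem, the authors ask whether the degree can be bounded in terms of the dimension. We show that it can.

\begin{thmB}
\begin{enumerate}
\item After decreasing $\epsilon(N,D)$ in Theorem~A, the fiber $F/H$ has a cover of degree at most $C(N,D)$ that is a nilpotent space.
\item For every $n$ there are $\epsilon(n),C(n)>0$ with the following property. A compact $n$-dimensional Alexandrov space $X$ with curvature at least $-\epsilon(n)/\diam(X)^2$ has a cover of degree at most $C(n)$ that is both a nilpotent space and a fiber bundle over a nilmanifold.
\end{enumerate}
\end{thmB}

The difficulty is the torsion in the homology of $\widetilde X$, whose order has no uniform bound. We handle it by localizing the following result.

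\begin{thmC}
For every $n$ and $D$ there is an integer $m_0\ge1$ with the following property. Let $Y$ be an Alexandrov space of dimension at most $n$, curvature at least $-1$ and diameter at most $D$, and let $\phi:Y\to Y$ be $1$-Lipschitz. Then for every field $\mathbb K$, every nonzero eigenvalue of $\phi_*$ on $H_*(Y;\mathbb K)$ is an $m_0$-th root of unity.
\end{thmC}

\begin{remark}
We do not know whether, under the hypotheses of Theorem~A alone, $X$ always has a finite nilpotent cover. Our argument needs almost nonexpanding gradient flows, and the bound $\sec\ge-1$ provides them only for short times. We also do not prove the conjecture of \cite{KPT} that torsion becomes central in a subgroup of bounded index.
\end{remark}

Unlike the proof in \cite{Wang}, our proof of Theorem~A does not use approximate groups. We map $\widetilde X$ into $\ell^2(G)$ by distance functions, in the manner of Fukaya \cite{Fuk} and Yamaguchi \cite{Y91,Y96}. Averaging approximate tangent planes, as in Reifenberg-type constructions such as \cite{FIKLN}, turns the image into an almost flat manifold on which $G$ acts exactly. Ghanaat's theorem \cite{Gh} identifies this manifold with $\N$.

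For local triviality we add Euclidean variables and apply Perelman's fibration theorem. This device appears in recent work of Jiang and Yao \cite[Theorem~2.4]{JY}. Extending \cite{Fuj}, they obtain the fiber bundles conjectured by Yamaguchi for collapsing Alexandrov spaces without boundary, with no group action. Our variant uses only Perelman's admissible maps and so permits boundary.

Theorems~B and~C combine three earlier ideas: the gradient push of \cite{KPT}, the rescaling argument of Yamaguchi \cite[Theorem~3.2]{Y12}, and a covering argument in the spirit of Gromov \cite{Gr}. We apply the last of these to the mapping cone of $\phi_*-\lambda$.

Sections~2 and~3 contain preliminaries and examples. Section~4 gives a criterion for topological submersions. Theorem~A is proved in Section~5, and Theorems~B and~C in Section~6.

\section{Preliminaries}
In statements about sequences, $o(1)$ tends to zero as $i\to\infty$. The constants $c,C>0$ are independent of $i$, and ``bounded'' means bounded independently of $i$.

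\subsection{Alexandrov spaces}
Alexandrov spaces are complete, connected and finite-dimensional, and may have boundary \cite{BGP}. We write $|xy|$ for distance, $d_A$ for the distance function from $A$, and $\Sigma_x$ for the space of directions. The set of directions of shortest paths from $x$ to $A$ is $\Uparrow_x^A$.

Angles are lower semicontinuous under Gromov--Hausdorff convergence of shortest paths. By \cite{Per}, open subsets of an Alexandrov space are ANRs, so they have no homology above their dimension.

Let $u$ be a minimum of finitely many functions $d_q+\mathrm{const}$. In a region where $u$ is $\kappa$-concave, it has a forward gradient flow $\Phi^t$, which is $e^{\kappa t}$-Lipschitz. Along the flow $u$ increases at rate $|\nabla u|^2$, and $|\nabla_xu|\ge d_xu(\xi)$ for all $\xi\in\Sigma_x$; see \cite{Pet07}.

\subsection{Admissible maps}
An MCS-space of dimension $j$ is a metrizable space that is locally an open cone over a compact MCS-space of dimension $j-1$; in dimension $-1$ it is empty. We call a map to a manifold a \emph{conical submersion} at $x$ if near $x$ it is topologically equivalent to a projection $A\times U\to U$. Here $A$ is an MCS-space and $U$ is open in the target.

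Finite sums $h=\mathrm{const}+\sum a_\alpha d_{A_\alpha}$, with $a_\alpha\ge0$ and $A_\alpha$ closed sets not containing $x$, are \emph{admissible} at $x$, up to a harmless normalization. Their scalar product is
\[
\langle h,h'\rangle=\sum_{\alpha,\beta}a_\alpha a'_\beta\cos\angle\bigl(\Uparrow_x^{A_\alpha},\Uparrow_x^{A'_\beta}\bigr).
\]

\begin{theorem}[{\cite{Per,Sie}; see \cite[\S4.1 and Theorem~6.8]{Kap}}]\label{thm:per}
\begin{enumerate}
\item Let $h_1,\dots,h_l$ be admissible at $x$. Suppose that $\langle h_a,h_b\rangle<0$ for $a\ne b$, and that some $\xi\in\Sigma_x$ satisfies $d_xh_a(\xi)>0$ for all $a$. Then $(h_1,\dots,h_l)$ is a conical submersion at $x$.
\item A proper conical submersion from a nonempty metric space to a connected manifold is a surjective fiber bundle map.
\end{enumerate}
\end{theorem}

\subsection{RCD spaces}\label{sec:rcd}
An $n$-dimensional Alexandrov space with curvature at least $\kappa$, equipped with $\mathcal H^n$, is $\RCD((n-1)\kappa,n)$ \cite{Pet11,ZZ}. An $\RCD(K,N)$ space has Hausdorff dimension at most $N$, and its universal cover is again $\RCD(K,N)$ \cite{MW}.

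Let $X_i$ be $\RCD(-\epsilon_i,N)$ spaces with $\epsilon_i\to0$ and $\diam X_i\le D$. Every pointed limit of their universal covers is an $\RCD(0,N)$ space with cocompact isometry group. By the splitting theorem \cite{Gig} and the argument of \cite{CG}, it is a product $\R^k\times Z$ with $Z$ compact.

We use the Margulis lemma of \cite{KW,DSZZ} in the following form. If $X$ is $\RCD(-\epsilon,N)$ and $\epsilon\diam(X)^2$ is small in terms of $N$, then $\pi_1(X)$ has a subgroup of index at most $C(N)$ admitting a central series with at most $N$ factors, all cyclic.

\subsection{Almost flat orbifolds}
The Gromov--Ruh theorem holds for orbifolds. We state it on the universal cover.

\begin{theorem}[{\cite{Gh}; see also \cite{Ding}}]\label{thm:gh}
Let $W$ be a complete simply connected Riemannian $k$-manifold, and let $\Lambda$ be a discrete cocompact group of isometries. Suppose that $\sup|\sec_W|\cdot\diam(W/\Lambda)^2$ is sufficiently small in terms of $k$. Then a diffeomorphism from $W$ onto a simply connected nilpotent Lie group conjugates $\Lambda$ to an almost crystallographic group.
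\end{theorem}

\begin{lemma}\label{lem:cryst}
Let $\Lambda\le\N\rtimes\Aut(\N)$ be almost crystallographic, and put $\Gamma=\Lambda\cap\N$ and $k=\dim\N$.
\begin{enumerate}
\item $[\Lambda:\Gamma]\le m(k)$.
\item A subgroup of finite index that is nilpotent modulo a finite normal subgroup lies in $\Gamma$.
\item Every normal torsion subgroup of $\Lambda$ is trivial.
\end{enumerate}
\end{lemma}
\begin{proof}
The finite group $\Lambda/\Gamma\le\Aut(\N)$ acts on $V=\N/[\N,\N]$ and preserves the image of $\Gamma$, which is a lattice. An automorphism acting trivially on $V$ is unipotent, so this action is faithful. This gives (1).

Let $g\in\Lambda\setminus\Gamma$ act on $V$ by $A\ne I$. Every finite-index subgroup of $\Gamma$ contains an element $\gamma$ whose image $\bar\gamma\in V$ is not fixed by $A$. The $j$-fold commutator $[g,[g,\dots[g,\gamma]]]$ lies in $\Gamma$ and has image $(A-I)^j\bar\gamma$. This is nonzero because $A$ has finite order. Hence all these commutators have infinite order. Since $\Gamma$ is torsion-free, (2) and (3) follow.
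\end{proof}

\section{Examples}
\subsection{Sharpness of the degree}
Let $Q\le\mathrm{GL}_k(\Z)$ be finite. It acts isometrically on a flat torus $T^k$, and it embeds in some $\mathrm{SU}(l)$. The manifold
\[
M=(T^k\times\mathrm{SU}(l))/Q
\]
has $\sec\ge0$ and $\pi_1(M)=\Z^k\rtimes Q$. By Lemma~\ref{lem:cryst}(2), a finite cover that fibers over a nilmanifold with fibers of finite fundamental group has degree at least $|Q|$. Thus $m(k)$ cannot be lowered. Here $\dim M$ is much larger than $k$; we do not claim an optimal bound in terms of the dimension alone.

\subsection{Singular fibers}
Let $S$ be the spherical suspension of a space with curvature at least $1$. The mapping torus of any isometry of $S$ is nonnegatively curved, so Theorem~A applies to it. Suspending $\mathbb{RP}^2$ gives non-manifold points, and suspending a hemisphere gives boundary. Lens spaces show that $H$ cannot be removed by a cover of bounded degree.

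\section{Topological submersions}
Let $e_1,\dots,e_k$ be the standard basis of $\R^k$.

\begin{proposition}\label{prop:sub}
Given $k\ge1$ and $C_0>0$, there is $\delta>0$ with the following property. Let $x$ be a point of an Alexandrov space $Y$, and let $q_1,\dots,q_l\ne x$. Let $v_1,\dots,v_l\in\R^k$ be unit vectors that include all $\pm e_j$ and satisfy
\[
\bigl|\cos\angle(\Uparrow_x^{q_\alpha},\Uparrow_x^{q_\beta})-\langle v_\alpha,v_\beta\rangle\bigr|\le\delta .
\]
Let $\Psi$ be a smooth $\R^k$-valued map near $(|q_1x|,\dots,|q_lx|)$ whose partial derivatives $b_\alpha$ at that point satisfy
\[
\sum_\alpha|b_\alpha|\le C_0,\qquad \Bigl\|\sum_\alpha b_\alpha v_\alpha^{T}-I\Bigr\|\le\delta .
\]
Then $f=\Psi(d_{q_1},\dots,d_{q_l})$ is a conical submersion at $x$.
\end{proposition}

\begin{proof}
In this proof $C$ depends only on $k$ and $C_0$. Put $\mathbf d_\alpha=d_{q_\alpha}-|q_\alpha x|$. After an affine change of the target,
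\[
f_j=\sum_\alpha b_{j\alpha}\mathbf d_\alpha+r_j(\mathbf d),\qquad \sum_\alpha b_{j\alpha}v_\alpha=2e_j,\qquad \sum_\alpha|b_{j\alpha}|\le C,
\]
where $r_j$ and $dr_j$ vanish at $0$.

Split $b_{j\alpha}=b^+_{j\alpha}-b^-_{j\alpha}$ into positive and negative parts. Add the same nonnegative numbers to both parts at the indices of $\pm e_1,\dots,\pm e_k$, so that $\sum_\alpha b^\pm_{j\alpha}v_\alpha=\pm e_j$ and $\sum_\alpha b^\pm_{j\alpha}\le C$. The functions $h_j^\pm=\sum_\alpha b^\pm_{j\alpha}\mathbf d_\alpha$ are admissible. Their scalar products are within $C\delta$ of those of the vectors $\pm e_j$, and $f_j=h_j^+-h_j^-+r_j(\mathbf d)$.

Let $E=\R^{2k+l}$ have coordinates $s_j,y_j,t_\alpha$. Define an inner product $\gamma$ on covectors as follows. First set
\[
\gamma(ds_j,ds_j)=\tfrac12,\qquad \gamma(ds_j,dy_j)=-\tfrac15,\qquad \gamma(dy_j,dy_j)=\tfrac1{10}.
\]
For $j\ne j'$, let all products of $ds_j,dy_j$ with $ds_{j'},dy_{j'}$ equal $-\mu$. Finally let $\gamma(dt_\alpha,dt_\alpha)=1$, and let the product of $dt_\alpha$ with any other coordinate covector be $-\mu'$. Choose $\mu=\mu(k)>0$, and then $\mu'=\mu'(k,l)>0$, so small that $\gamma$ is positive definite.

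For $\eta>0$, put $z_j=s_j+y_j-r_j(-t/\eta)$, and consider the following functions on $Y\times E$:
\begin{equation}\label{eq:four}
P_j=h_j^++s_j,\qquad Q_j=h_j^-+z_j,\qquad S_\alpha=\eta\,\mathbf d_\alpha+t_\alpha,\qquad y_j .
\end{equation}
To make them admissible, add a function $\sigma_j(t)$ to the entry $\gamma(ds_j,dy_j)$. This changes $|dz_j|^2$ by $2\sigma_j$. It does not change the norms of the other $dz_{j'}$ or of the coordinate covectors. We can therefore choose $\sigma_j$, with $\sigma_j(0)=0$, so that every $|dz_j|$ is constant near $0$.

Extend the resulting Riemannian metric to $E$, flat outside a compact set. Then $Y\times E$ is an Alexandrov space. A smooth function with constant nonzero gradient norm is locally a positive multiple of the distance from a sublevel set, plus a constant. Hence the functions \eqref{eq:four} are admissible at $(x,0)$.

Scalar products add over the two factors, and $dz_j=ds_j+dy_j$ at $0$. Therefore
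\[
\langle P_j,Q_j\rangle\le-\tfrac7{10}+C\delta,\qquad \langle P_j,y_j\rangle=-\tfrac15,\qquad \langle Q_j,y_j\rangle=-\tfrac1{10}.
\]
The product of one of $P_j,Q_j,y_j$ with one of $P_{j'},Q_{j'},y_{j'}$, for $j\ne j'$, is at most $-\mu+C\delta$. The product of $S_\alpha$ with any other function in \eqref{eq:four} is at most $-\mu'+C\eta$.

All these numbers are negative if $\delta$ is small in terms of $k$ and $C_0$, and $\eta$ is then chosen small. All the functions increase in the direction $\sum\partial_{s_j}+\sum\partial_{y_j}+\sum\partial_{t_\alpha}$. By Theorem~\ref{thm:per}(1), $(P,Q,S,y)$ is a conical submersion at $(x,0)$.

Consequently, the restriction of $y$ to $\{P=Q=S=0\}$ is a conical submersion there. This set is the graph, over a neighborhood of $x$, of
\[
s_j=-h_j^+,\qquad t=-\eta\,\mathbf d,\qquad y_j=h_j^+-h_j^-+r_j(\mathbf d)=f_j .
\]
So the restriction of $y$ is topologically equivalent to $f$.
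\end{proof}

\section{Construction of fiber bundles}
\subsection{An equivariant almost flat base}
\begin{theorem}\label{thm:base}
Let $X_i$ satisfy the hypotheses of Theorem~A with $\epsilon_i\to0$. Let $Y_i$ be their universal covers and $G_i$ the deck groups. After passing to a subsequence, there are complete simply connected Riemannian $k$-manifolds $W_i$ with isometric $G_i$-actions, and equivariant surjections $f_i:Y_i\to W_i$, such that:
\begin{enumerate}
\item $\sup|\sec_{W_i}|\to0$, and $W_i$ has injectivity radius at least $1$;
\item $f_i$ is $C$-Lipschitz, and preimages of unit balls have diameter at most $C$;
\item $f_i$ is a conical submersion, and a smooth submersion if $X_i$ is a closed Riemannian manifold.
\end{enumerate}
\end{theorem}

\begin{proof}
By Subsection~\ref{sec:rcd}, we may assume that $(Y_i,p_i)$ converges to $\R^k\times Z$ with $Z$ compact. If $k=0$, let $W_i$ be a point. Assume $k\ge1$, and drop the index $i$.

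\smallskip\noindent\emph{Step 1: distant points.}
Choose $R\to\infty$ so slowly that the convergence is realized on $B_{20R}(p)$ with additive error $o(1)$. Let $u$ be the $\R^k$-component of the approximation, with $u(p)=0$. Then
\[
|u(x)-u(y)|-o(1)\le|xy|\le|u(x)-u(y)|+C,
\]
and $|xy|=|u(x)-u(y)|+o(1)$ when $|xy|\ge R/100$.

Call $q$ \emph{distant} if $R/3\le|pq|\le5R$, and put $v_q=-u(q)/|u(q)|$. Uniformly for distant $q,q'$ and for $x$ at bounded distance from $p$, we have
\begin{align}
|xq|&=|pq|+\langle v_q,u(x)\rangle+o(1),\label{eq:lin}\\
\cos\angle qxq'&=\langle v_q,v_{q'}\rangle+o(1),\label{eq:ang}
\end{align}
for all choices of shortest paths. The first formula is the Euclidean expansion.

For the second, pass to a subsequence on which $v_q\to v$ and $v_{q'}\to v'$. By \eqref{eq:lin}, limits of shortest paths from $x$ to $q$ are rays in the Euclidean direction $-v$. Hence $\liminf\angle qxq'\ge\angle(v,v')$. Take a distant point $q''$ with $v_{q''}\to-v$. The three angles at $x$ between $q,q',q''$ sum to at most $2\pi$. The lower bounds for the two angles involving $q''$ then give $\limsup\angle qxq'\le\angle(v,v')$.

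\smallskip\noindent\emph{Step 2: a map to Hilbert space.}
Let $\nu$ be the number of points of $Gp$ in $B_{R/200}(p)$. The orbit is $D$-dense, and $B_{11R}(p)$ is covered by boundedly many translates of $B_{R/200}(p)$. Hence every ball of radius $R/100$ contains at least $\nu$ orbit points, and every ball of radius $10R$ contains at most $C\nu$.

Fix a smooth function $\varphi$ that equals $1$ on $(-\infty,1]$, vanishes on $[3,\infty)$, and has $\varphi'<0$ on $(1,3)$. Define
\[
J:Y\to\ell^2(G),\qquad J(x)_g=\nu^{-1/2}R\,\varphi\bigl(d_{gp}(x)/R\bigr).
\]
This map is $C$-Lipschitz and equivariant for the left regular representation. Put $z_0=J(p)$ and $z_g=gz_0$.

Let $S=\{g:R/2\le d_{gp}(p)\le4R\}$. Define a linear map $T:\R^k\to\ell^2(G)$, with values supported in $S$, by
\[
(Ty)_g=\nu^{-1/2}\varphi'\bigl(d_{gp}(p)/R\bigr)\langle v_{gp},y\rangle .
\]
By \eqref{eq:lin}, Taylor's formula and $|S|\le C\nu$,
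\begin{equation}\label{eq:J}
J(x)=z_0+Tu(x)+o(1)\qquad\text{when $|px|$ is bounded.}
\end{equation}
We also claim that, for all $y\in\R^k$ and $x\in Y$,
\begin{equation}\label{eq:low}
c|y|\le|Ty|\le C|y|,\qquad |J(x)-z_0|\ge c\min\{|px|,R\}-C .
\end{equation}
The upper bound is clear. Given $y\ne0$, at least $\nu$ orbit points $q$ have $u(q)$ within $R/50$ of $-2Ry/|y|$. They satisfy $1.9R\le|pq|\le2.1R$ and $\langle v_q,y\rangle\ge|y|/2$. This gives the lower bound for $T$.

If $|px|\le6R$, take $y=u(x)$. For the same points $q$, convexity of the Euclidean norm gives $|xq|\ge|pq|+|y|/2-o(1)$, and the bound for $J$ follows. If $|px|>6R$, then $J(x)$ and $z_0$ have disjoint supports, and $|z_0|\ge R$. This proves \eqref{eq:low}.

Let $L=z_0+T(\R^k)$. By \eqref{eq:J} and \eqref{eq:low}, within bounded distance of $z_0$, each of $J(Y)$ and $L$ lies in an $o(1)$-neighborhood of the other. The same holds for $J(Y)$ and $gL$ near $z_g$.

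Let $\pr_0$ and $\pr_g$ be the orthogonal projections onto $L$ and $gL$, with linear parts $P_0$ and $P_g$. If $|z_g-z_0|$ is bounded, then the unit disc of $gL$ about $z_g$ lies within $o(1)$ of $L$. Both planes have dimension $k$. Therefore
\begin{equation}\label{eq:planes}
\|P_g-P_0\|=o(1),\qquad |\pr_g(z_0)-z_0|=o(1).
\end{equation}

\smallskip\noindent\emph{Step 3: the base.}
Fix a constant $\sigma\ge2$ with $J(\bar B_D(p))\subset B_\sigma(z_0)$. Let $\theta\ge0$ be a smooth function equal to $1$ on $[0,25]$ and to $0$ on $[36,\infty)$. On $\Omega=\bigcup_gB_{4\sigma}(z_g)$, define
\[
w_g(z)=\frac{\theta(|z-z_g|^2/\sigma^2)}{\sum_h\theta(|z-z_h|^2/\sigma^2)}.
\]
On $B_{4\sigma}(z_0)$, only the finitely many $z_g\in B_{10\sigma}(z_0)$ contribute, and those in $B_\sigma(z_0)$ have numerator $1$. The former points lie near a $k$-plane, so they split into boundedly many sets of diameter less than $\sigma$. Each such set, translated by an element of $G$, lies in $B_\sigma(z_0)$. Hence $\sum_g\|D^jw_g\|\le C$ for $j\le4$.

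Set $Q=\sum w_gP_g$ and $\mathbf m=\sum w_g\pr_g$. By \eqref{eq:planes}, $Q-P_0$ and $\mathbf m-\pr_0$ are $o(1)$ in $C^4(B_{4\sigma}(z_0))$. Let $P(z)$ be the Riesz projection of $Q(z)$ for the part of its spectrum near $1$. Then $P-P_0$ is also $o(1)$ in $C^4$. Define
\[
W'=\{z\in\Omega:(I-P(z))(z-\mathbf m(z))=0\}.
\]
This set is $G$-invariant, because every ingredient is equivariant.

The operator $I-P_0$ is injective on the range of $I-P(z)$. On $B_{4\sigma}(z_0)$, the defining equation is therefore equivalent to
\[
(I-P_0)(I-P(z))(z-\mathbf m(z))=0.
\]
The left side is $o(1)$-close in $C^4$ to $z-\pr_0(z)$. So $W'\cap B_{4\sigma}(z_0)$ lies within $o(1)$ of $L$. By the implicit function theorem, over $L\cap B_{3\sigma}(z_0)$ it is a graph of $C^4$-norm $o(1)$.

It follows that every point of $W'$ lies within $o(1)$ of $J(Y)$, and hence within $\sigma+o(1)$ of some $z_g$. Thus $W'$ is a complete $k$-manifold satisfying (1).

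The graph description also shows that the nearest-point projection $\Pi$ onto $W'$ is well defined and smooth on $\bigcup_gB_\sigma(z_g)$. It is equivariant, and on $B_\sigma(z_0)$ it is $o(1)$-close to $\pr_0$ in $C^1$. Put $f=\Pi\circ J$. This map is equivariant and $C$-Lipschitz. Since $|f-J|=o(1)$, \eqref{eq:low} gives the rest of (2).

\smallskip\noindent\emph{Step 4: the submersion property.}
By equivariance it suffices to consider $x\in\bar B_D(p)$. Use $\chi(z)=T^{-1}P_0(z-z_0)$ as a chart of $W'$. Near $x$, the map $\chi\circ f$ is a smooth function of the distances $d_{gp}$, $g\in S$. Its partial derivatives at $x$ are
\[
b_g=\nu^{-1/2}\varphi'\bigl(d_{gp}(x)/R\bigr)A\mathbf 1_g,\qquad A=D(\chi\circ\Pi)(J(x))=T^{-1}P_0+o(1),
\]
where $(\mathbf 1_g)$ is the standard basis of $\ell^2(G)$.

The operator $A$ is bounded and has rank at most $k$, so $\sum|A\mathbf 1_g|^2\le C$. The Cauchy--Schwarz inequality gives $\sum|b_g|\le C$. Moreover,
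\[
\sum_gb_gv_{gp}^T=AT+o(1)=I+o(1).
\]
Adjoin $2k$ distant points with $v_q=\pm e_j+o(1)$, on which the map does not depend. By \eqref{eq:ang} and Proposition~\ref{prop:sub}, $f$ is a conical submersion at $x$.

Suppose that $Y$ is a Riemannian manifold. The average of $d_q$ over $q$ in a ball of radius $o(1)$ about $p$ is a $C^1$ function, whose gradient is the average of the gradients. Let $\tilde d$ be a smooth function $o(1)$-close to it in $C^1$, and use $\tilde d\circ g^{-1}$ in place of $d_{gp}$ in the definition of $J$. The preceding estimates are unchanged. By \eqref{eq:ang}, the gradients of $\tilde d\circ g^{-1}$ and $\tilde d\circ h^{-1}$ at $x$ have inner product $\langle v_{gp},v_{hp}\rangle+o(1)$. The gradients of the components of $\chi\circ f$ therefore have Gram matrix $I+o(1)$, and $f$ is a smooth submersion.

Finally, let $W$ be the universal cover of the component of $W'$ containing $f(Y)$. Since $Y$ is simply connected, $f$ lifts to $W$. The $G$-action lifts uniquely so that this lift is equivariant. Properties (1)--(3) persist. The lift is proper by (2), and hence surjective by Theorem~\ref{thm:per}(2).
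\end{proof}

\subsection{Fiber bundles over nilmanifolds and infranilmanifolds}
\begin{proof}[Proof of Theorem~A]
It suffices to prove the conclusion for large $i$ in Theorem~\ref{thm:base}. By property (2) there, $G$ acts properly on $W$, the kernel $H$ of the action is finite, and $\diam(W/G)\le CD$. Theorem~\ref{thm:gh} identifies $W$ with $\N$ and $G/H$ with an almost crystallographic group $\Lambda=\rho(G)$. In particular, $G$ has Hirsch rank $\dim\N$.

By Theorem~\ref{thm:per}(2), $f$ is a fiber bundle with compact fiber $F$. The base is contractible, so $F\subset\widetilde X$ is a homotopy equivalence. Hence $F$ is simply connected.

Let $G'\le G$ have finite index, with $\rho(G')$ torsion-free. Then $\rho(G')$ acts freely on $\N$, and
\begin{equation}\label{eq:quot}
\widetilde X/G'\longrightarrow\N/\rho(G')
\end{equation}
is a proper conical submersion. It is therefore a fiber bundle, with fiber $F/(G'\cap H)$.

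Take $G'=\rho^{-1}(\N)$. Lemma~\ref{lem:cryst}(1) gives the first assertion of (1). If another finite cover fibers as in (1), its fundamental group is nilpotent modulo a finite normal subgroup. By Lemma~\ref{lem:cryst}(2), that group lies in $\rho^{-1}(\N)$. This proves (1).

If $X$ fibers as in (2), then $G$ is torsion-free modulo a finite normal subgroup, and this subgroup is the set of elements of finite order. Conversely, suppose that these elements form a subgroup. It is normal, so it lies in $H$ by Lemma~\ref{lem:cryst}(3). Since $H$ is finite, $\Lambda$ is then torsion-free, and \eqref{eq:quot} applies with $G'=G$.

For (3), put $b=b_1(X)$. A surjection $G\to\Z^b$ factors through a homomorphism $h:\Lambda\to\Z^b$. By Malcev's theorem, $h|_{\Lambda\cap\N}$ extends uniquely to a surjective Lie homomorphism $\tilde h:\N\to\R^b$. For $(a,\vartheta)\in\Lambda$, invariance of $h$ under conjugation gives $\tilde h\circ\vartheta=\tilde h$. Hence $(a,\vartheta)\mapsto\tilde h(a)$ is a homomorphism. It agrees with $h$ on a subgroup of finite index, and so equals $h$. Thus $\tilde h\circ f$ descends to a conical submersion $X\to\R^b/\Z^b$, which is a fiber bundle.

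In the Riemannian case all these maps are proper smooth submersions, and Ehresmann's theorem applies.
\end{proof}

Together with Section~3.1, this also proves Theorem~\ref{thm:smooth}.

\section{Nilpotent covers}
\subsection{Eigenvalues of almost nonexpanding maps}
In this subsection, $Y_i$ are Alexandrov spaces of dimension at most $n$ and curvature at least $-1$. We fix fields $\mathbb K_i$ and nonzero elements $\lambda_i\in\mathbb K_i$ whose multiplicative orders, possibly infinite, tend to infinity. Homology has coefficients in $\mathbb K_i$.

Given an inclusion $\iota:U\subset V$ and a map $\phi_i:U\to V$, we call $(V,U)$ \emph{acyclic} if
\[
\phi_{i*}-\lambda_i\iota_*:H_*(U)\longrightarrow H_*(V)
\]
is bijective.

\begin{proposition}\label{prop:global}
Let $O_i\subset Y_i$ be open sets of bounded diameter, and let $K_i\subset O_i$ be compact. Suppose that $O_i$ contains the $r$-neighborhood of $K_i$ for a fixed $r>0$, and that $K_i\subset O_i$ is a homotopy equivalence. Let $\phi_i:O_i\to O_i$ be $(1+o(1))$-Lipschitz, with $\phi_i(K_i)\subset K_i$. Then $(O_i,O_i)$ is acyclic for large $i$.
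\end{proposition}

Theorem~C follows by contradiction, taking $K_i=O_i=Y_i$. We prove the proposition together with a local statement.

\begin{lemma}\label{lem:local}
Suppose that $(Y_i,a_i)\to(Y_\infty,a)$, that $\phi_i:B_r(a_i)\to Y_i$ is $(1+o(1))$-Lipschitz, and that $\phi_i(a_i)\to a$. For every $\epsilon>0$ there is $\epsilon'>0$ such that, for large $i$, there is an acyclic pair of open sets with
\[
B_{\epsilon'}(a_i)\subset U_i\subset V_i\subset B_\epsilon(a_i).
\]
\end{lemma}

In Proposition~\ref{prop:global} we may assume that $Y_i$, pointed in $K_i$, converges to a space $Y_\infty$. We use downward induction on $d=\dim Y_\infty\le n$. The first step below starts the induction, because its hypothesis is vacuous when $d=n$.

\begin{proof}[The proposition in dimensions greater than $d$ implies the lemma in dimension $d$]
Our $\epsilon'$ will depend only on $Y_\infty,a,r,\epsilon$, so we may pass to subsequences when checking acyclicity.

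If $d=0$, take $U_i=V_i=Y_i$. This pair is acyclic by the proposition, applied after rescaling to diameter $1$, or trivially if $Y_i$ is a point. Assume $d\ge1$.

\smallskip\noindent\emph{Choice of a center and a scale.}
Fix a finite $\pi/8$-net $\{\xi_\alpha\}$ in $\Sigma_a$, which has dimension $d-1$. For small $\theta$, the $\pi/8$-ball about $\xi_\alpha$ contains $N_\alpha\ge c\theta^{1-d}$ directions of shortest paths with pairwise angles greater than $\theta$. On the other hand, a $\theta/2$-separated set in a space of curvature at least $1$ and dimension at most $d-2$ has at most $C\theta^{2-d}$ points, and is empty if $d=1$. Fix $\theta<1$ so small that every $N_\alpha$ exceeds this number, and put
\[
\tau=\sin(\theta/4)/\max_\alpha N_\alpha .
\]

Choose points $q_{\alpha\beta}$ on these shortest paths, so near $a$ that $\tilde\angle q_{\alpha\beta}aq_{\alpha\beta'}>\theta$ for $\beta\ne\beta'$. Lift them to $Y_i$, and let $d_{\alpha\beta}$ be the distance functions from the lifts. Put
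\[
w_i=\min_\alpha\frac1{N_\alpha}\sum_\beta\bigl(d_{\alpha\beta}-d_{\alpha\beta}(a_i)\bigr).
\]
For each direction at $a$, there is $\alpha$ such that it makes an angle at most $\pi/4$ with all the paths to the $q_{\alpha\beta}$. By hinge comparison, $\lim w_i(x)\le-|ax|/2$ on some ball $\bar B_{r_0}(a)$. Decrease $r_0$ so that $r_0<\min\{r,\epsilon\}$ and all $d_{\alpha\beta}$ are $\kappa$-concave on $B_{3r_0}(a_i)$, with $\kappa r_0\le\tau/2$.

Let $b_i$ maximize $w_i$ on $\bar B_{r_0}(a_i)$. Then $b_i\to a$. On this ball define
\[
u_i=\min_{\alpha,\beta}\bigl(d_{\alpha\beta}-d_{\alpha\beta}(b_i)\bigr),\qquad
\delta_i=\max\{|b_ix|:u_i(x)\ge-\tau|b_ix|\}.
\]
Since $\lim u_i\le\lim w_i$ and $\tau<1/2$, we have $\delta_i\to0$.

\smallskip\noindent\emph{If $\delta_i>0$, every limit $(Y',b)$ of $(\delta_i^{-1}Y_i,b_i)$ has dimension greater than $d$.}
Let $x_i$ realize $\delta_i$, and let $\zeta_i$ be the direction of a shortest path from $b_i$ to $x_i$. Let $\omega_{\alpha\beta}$ be the least angle between $\zeta_i$ and a shortest path to the lift of $q_{\alpha\beta}$. We have
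\begin{equation}\label{eq:crit}
d_{\alpha\beta}(x_i)\ge d_{\alpha\beta}(b_i)-\tau\delta_i\qquad\text{for all }\alpha,\beta .
\end{equation}
First variation and $\kappa$-concavity give $\cos\omega_{\alpha\beta}\le\tau+o(1)$. Since $b_i$ is a local maximum of $w_i$, some $\alpha$ satisfies $\sum_\beta\cos\omega_{\alpha\beta}\ge0$. Fix this $\alpha$ along a subsequence. Then $\cos\omega_{\alpha\beta}\ge-N_\alpha\tau-o(1)$ for every $\beta$.

In the nonnegatively curved space $Y'$, the paths under consideration converge to a unit segment $bx$ with direction $\zeta$ and to rays $\gamma_\beta$ with directions $\eta_\beta$. Lower semicontinuity of angles gives $\cos\angle(\zeta,\eta_\beta)\ge-N_\alpha\tau$. By \eqref{eq:crit}, $|x\gamma_\beta(t)|\ge t-\tau$, so hinge comparison with $t\to\infty$ gives $\cos\angle(\zeta,\eta_\beta)\le\tau$. Thus
\[
|\angle(\zeta,\eta_\beta)-\pi/2|\le\theta/4 .
\]
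Monotonicity of comparison angles gives $\angle(\eta_\beta,\eta_{\beta'})\ge\theta$ for $\beta\ne\beta'$.

By hinge comparison in $\Sigma_b$, the directions at $\zeta$ toward the $\eta_\beta$ are $\theta/2$-separated. They are $N_\alpha$ points in a space of dimension $\dim Y'-2$. Our choice of $\theta$ forces $\dim Y'>d$.

\smallskip\noindent\emph{Passing to the smaller scale.}
Put $s_0=\tau r_0/2$, and within $B_{r_0}(a_i)$ let
\[
U(s)=\{u_i>-s\},\qquad K_i=\{u_i\ge-\delta_i\}.
\]
For $\delta_i<s\le s_0$, we have
\begin{equation}\label{eq:balls}
B_s(b_i)\subset U(s)\subset B_{s/\tau}(b_i).
\end{equation}
If $x\in U(s_0)\setminus K_i$, then $|b_ix|>\delta_i$, so $u_i(x)<-\tau|b_ix|$. Concavity along a shortest path from $x$ to $b_i$ gives $|\nabla_xu_i|\ge\tau-\kappa r_0\ge\tau/2$.

The gradient flow $\Phi^t$ of $u_i$ therefore preserves $U(s)$ and $K_i$, and maps $U(s)$ into $K_i$ when $t\ge4s/\tau^2$. In particular, $K_i\subset U(s)$ is a homotopy equivalence.

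Take $U_i=U(\tau s_0/2)$ and $V_i=U(s_0)$. By \eqref{eq:balls}, for large $i$ we have $\phi_i(U_i)\subset V_i$, and the required inclusions hold with $\epsilon'=\tau s_0/4$. If $\delta_i=0$, then $K_i$ is a point. Both sets are then contractible, and the pair is acyclic because $\lambda_i\ne1$.

If $\delta_i>0$, put $O_i=U(2\delta_i)$. There are $s_i\to0$, with $s_i>\delta_i$, such that $\phi_i(O_i)\subset U(s_i)$. The map
\[
\psi_i=\Phi^{4s_i/\tau^2}\circ\phi_i:O_i\longrightarrow K_i
\]
is $(1+o(1))$-Lipschitz and homotopic to $\phi_i$ in $V_i$. After rescaling by $\delta_i^{-1}$, the set $O_i$ has diameter at most $4/\tau$ and contains the unit neighborhood of $K_i$. By the proposition in higher dimension, $\psi_{i*}-\lambda_i$ is bijective on $H_*(O_i)$. The inclusions $O_i\subset U_i\subset V_i$ are homotopy equivalences, so $(V_i,U_i)$ is acyclic.
\end{proof}

\begin{proof}[The lemma in dimension $d$ implies the proposition in dimension $d$]
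Realize the convergence in a common metric space. After passing to a subsequence, $\phi_i|_{K_i}$ converges to a $1$-Lipschitz self-map $\phi_\infty$ of a compact set $K_\infty$. The closure of its positive iterates is a compact semigroup, and so contains an idempotent $e$.

Choose integers $m_i\ge1$, growing slowly enough, such that $\phi_i^{m_i}|_{K_i}\to e$, the maps $\phi_i^{m_i}$ are $(1+o(1))$-Lipschitz, and the orders of $\lambda_i^{m_i}$ tend to infinity. Bijectivity of $\phi_{i*}^{m_i}-\lambda_i^{m_i}$ implies that of its factor $\phi_{i*}-\lambda_i$. We may therefore assume that $\phi_\infty=e$ is a retraction onto a compact set $A\subset K_\infty$.

Drop the index $i$. For a pair $(V,U)$, form the mapping cone of singular chains
\[
\mathcal C_q(V,U)=C_q(V)\oplus C_{q-1}(U),\qquad
\partial(\alpha,\beta)=(\partial\alpha+\phi_\#\beta-\lambda\beta,\,-\partial\beta).
\]
The pair is acyclic exactly when this complex has no homology. Define the support of $(\alpha,\beta)$ to be the union of the supports of $\alpha$ and $\beta$ and the $\phi$-image of the latter. The operator $\partial$ does not enlarge supports.

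Apply Lemma~\ref{lem:local} at the points of $A$, and use compactness. For every $\epsilon>0$ we obtain $\epsilon'>0$ such that, for large $i$ and all $a\in A$, each cycle of $\mathcal C(O,O)$ supported in $B_{\epsilon'}(a)$ bounds a chain supported in $B_\epsilon(a)$. Choose $\epsilon_{n+1}>\dots>\epsilon_0>\epsilon_{-1}>0$ so that $3\epsilon_{q-1}$ serves as $\epsilon'$ for $\epsilon=\epsilon_q$.

Let $\mathcal C'\subset\mathcal C(O,O)$ be the subcomplex spanned by the basis elements $\sigma$ supported in $B_{\epsilon_{-1}}(a_\sigma)$ for some $a_\sigma\in A$. By induction on $q=\deg\sigma\le n+1$, we define chains $h\sigma$ supported in $B_{\epsilon_q}(a_\sigma)$ with
\[
\partial h\sigma=\sigma-h\partial\sigma .
\]
This is possible because the right side is a cycle supported in $B_{3\epsilon_{q-1}}(a_\sigma)$. Thus every cycle of $\mathcal C'$ of degree at most $n+1$ bounds in $\mathcal C(O,O)$.

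The complex $\mathcal C(O,O)$ has no homology above degree $n+1$. By the five lemma, each of its classes is represented by a cycle $c\in\mathcal C(K,K)$. The map $(\alpha,\beta)\mapsto(0,\alpha)$ is a chain homotopy from $\phi_\#$ to multiplication by $\lambda$. Hence $\lambda c$ is homologous to $\phi_\#c$.

The set $\phi(K)$ lies within $o(1)$ of $A$, and $\phi$ moves its points by $o(1)$. Barycentric subdivision and its natural chain homotopy commute with $\phi_\#$. So $\phi_\#c$ is homologous to a cycle of $\mathcal C'$, and therefore bounds. Since $\lambda\ne0$, so does $c$.
\end{proof}

\subsection{Covers of bounded degree}
\begin{lemma}\label{lem:alg}
Let $G'$ have a central series with at most $n$ factors, all cyclic, and let it act on a space $Y$ with finitely generated integral homology. Suppose that $G'$ is generated by elements whose eigenvalues on $H_*(Y;\overline{\mathbb F}_\ell)$ are $m_0$-th roots of unity for every prime $\ell$. Then a subgroup of index at most $m_0^{n^2}$ acts nilpotently on $H_*(Y;\Z)$.
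\end{lemma}
\begin{proof}
Let $G''$ be the normal closure of the $m_0$-th powers of these generators. Each lower central factor of $G'/G''$ has exponent dividing $m_0$. Thus $G'/G''$ has exponent dividing $m_0^n$, and hence order at most $m_0^{n^2}$.

The image of $G'$ in $\mathrm{GL}(H_*(Y;\mathbb F_\ell))$ is a finite nilpotent group. The chosen powers are unipotent, so they lie in its normal Sylow $\ell$-subgroup. Hence $G''$ acts nilpotently on $H_*(Y;\mathbb F_\ell)$, and on its submodule $A/\ell A$, where $A=H_*(Y;\Z)$.

Let $I$ be the augmentation ideal of $G''$, and suppose that $A$ has $r$ generators. Then $I^{rj}A\subset\bigcap_\ell\ell^jA$ for all $j$. This intersection is zero for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
A connected space of CW type is nilpotent if its fundamental group is nilpotent and acts nilpotently on the integral homology of the universal cover \cite[Chapter~II, \S2]{HMR}. The homology of the ANR $\widetilde X$ is carried by the compact set $F$, so it is finitely generated. Let $G'\le G$ be the subgroup given by the Margulis lemma.

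(1) By Lemma~\ref{lem:cryst}(3), $H$ is the largest finite normal subgroup of $G$. Thus it does not depend on the choice of $f$. We claim that, for small $\epsilon$, the eigenvalues of its elements on every $H_*(\widetilde X;\overline{\mathbb F}_\ell)$ have order bounded in terms of $N$ and $D$.

Otherwise there is a sequence as in Theorem~\ref{thm:base}, with elements $h_i\in H_i$ and eigenvalues $\lambda_i$ whose orders tend to infinity. Choose $w_i\in W_i$, and put
\[
K_i=f_i^{-1}(w_i),\qquad O_i=f_i^{-1}(B_1(w_i)).
\]
The isometry $h_i$ preserves both sets, and $K_i\subset O_i\subset Y_i$ are homotopy equivalences. By Theorem~\ref{thm:base}(2), Proposition~\ref{prop:global} applies. This is a contradiction.

Now apply Lemma~\ref{lem:alg} to $H\cap G'$ acting on $F$. It gives the required cover of $F/H$.

(2) Normalize $\diam X=1$, so that Theorem~A applies with $N=n$ and $D=1$. The cover $\widetilde X/G'$ has diameter at most $C(n)$. Hence $G'$ is generated by elements that displace a base point $p$ by at most $3C(n)$. We claim that, for small $\epsilon(n)$, the eigenvalues of such elements on every $H_*(\widetilde X;\overline{\mathbb F}_\ell)$ have order bounded in terms of $n$.

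Otherwise, take spaces $X_i$ with curvature at least $-\epsilon_i$, where $\epsilon_i\to0$, and such elements $g_i$ with eigenvalues $\lambda_i$ whose orders tend to infinity. By Theorem~\ref{thm:base}, the fiber $F_i$ through $p_i$ has bounded diameter.

Multiply all distances by $\sqrt{\epsilon_i}$. The curvature is now at least $-1$, while $\diam F_i$ and the displacement of $g_i$ at $p_i$ tend to zero. Along a subsequence, Lemma~\ref{lem:local} gives acyclic pairs $(V_i,U_i)$ for $g_i$ with $F_i\subset U_i$.

The map $H_*(V_i)\to H_*(Y_i)$ is surjective, because $F_i\subset Y_i$ is a homotopy equivalence. Therefore $g_{i*}-\lambda_i$ is surjective on the finite-dimensional space $H_*(Y_i)$. This contradicts the choice of $\lambda_i$.

Lemma~\ref{lem:alg} now gives a subgroup $G''\le G$, of index bounded in terms of $n$, such that $\widetilde X/G''$ is a nilpotent space. By Lemma~\ref{lem:cryst}(2), $\rho(G'')\subset\N$. Hence \eqref{eq:quot} exhibits $\widetilde X/G''$ as a fiber bundle over a nilmanifold.
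\end{proof}

\begin{thebibliography}{99}
\bibitem{An} M.~Anderson, \emph{Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem}, Duke Math. J. 68 (1992), 67--82.
\bibitem{BGP} Yu.~Burago, M.~Gromov, G.~Perelman, \emph{A.~D.~Alexandrov spaces with curvature bounded below}, Russian Math. Surveys 47 (1992), no.~2, 1--58.
\bibitem{CG} J.~Cheeger, D.~Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971), 119--128.
\bibitem{DSZZ} Q.~Deng, J.~Santos-Rodr\'iguez, S.~Zamora, X.~Zhao, \emph{Margulis lemma on $\RCD(K,N)$ spaces}, Anal. PDE 18 (2025), 2481--2536.
\bibitem{Ding} Y.~Ding, \emph{A restriction for singularities on collapsing orbifolds}, arXiv:1101.4444.
\bibitem{FIKLN} C.~Fefferman, S.~Ivanov, Y.~Kurylev, M.~Lassas, H.~Narayanan, \emph{Reconstruction and interpolation of manifolds I}, Found. Comput. Math. 20 (2020), 1035--1133.
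\bibitem{Fr} S.~Friedland, \emph{The maximal orders of finite subgroups in $\mathrm{GL}_n(\mathbb Q)$}, Proc. Amer. Math. Soc. 125 (1997), 3519--3526.
\bibitem{Fuj} T.~Fujioka, \emph{A fibration theorem for collapsing sequences of Alexandrov spaces}, arXiv:1905.05484.
\bibitem{Fuk} K.~Fukaya, \emph{Collapsing Riemannian manifolds to ones of lower dimensions}, J. Differential Geom. 25 (1987), 139--156.
\bibitem{FY} K.~Fukaya, T.~Yamaguchi, \emph{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. 136 (1992), 253--333.
\bibitem{Gh} P.~Ghanaat, \emph{Diskrete Gruppen und die Geometrie der Reperb\"undel}, J. Reine Angew. Math. 492 (1997), 135--178.
\bibitem{Gig} N.~Gigli, \emph{The splitting theorem in non-smooth context}, Mem. Amer. Math. Soc. 317 (2026), no.~1609.
\bibitem{Gr} M.~Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. 56 (1981), 179--195.
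\bibitem{HMR} P.~Hilton, G.~Mislin, J.~Roitberg, \emph{Localization of nilpotent groups and spaces}, North-Holland, 1975.
\bibitem{HHWZ} H.~Huang, X.-T.~Huang, J.~Wang, X.~Zhu, \emph{Fibrations, the first Betti number, and almost nonnegative Ricci curvature}, arXiv:2605.24380.
\bibitem{JY} Y.~Jiang, X.~Yao, \emph{Fiber bundle theorems for collapsing Alexandrov spaces}, arXiv:2612.03920.
\bibitem{Kap} V.~Kapovitch, \emph{Perelman's stability theorem}, Surv. Differ. Geom. 11 (2007), 103--136.
\bibitem{KPT} V.~Kapovitch, A.~Petrunin, W.~Tuschmann, \emph{Nilpotency, almost nonnegative curvature, and the gradient flow on Alexandrov spaces}, Ann. of Math. 171 (2010), 343--373.
\bibitem{KW} V.~Kapovitch, B.~Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.
\bibitem{MW} A.~Mondino, G.~Wei, \emph{On the universal cover and the fundamental group of an $\RCD^*(K,N)$-space}, J. Reine Angew. Math. 753 (2019), 211--237.
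\bibitem{Per} G.~Perelman, \emph{Elements of Morse theory on Aleksandrov spaces}, St. Petersburg Math. J. 5 (1994), 205--213.
\bibitem{Pet07} A.~Petrunin, \emph{Semiconcave functions in Alexandrov's geometry}, Surv. Differ. Geom. 11 (2007), 137--201.
\bibitem{Pet11} A.~Petrunin, \emph{Alexandrov meets Lott--Villani--Sturm}, M\"unster J. Math. 4 (2011), 53--64.
\bibitem{Sie} L.~Siebenmann, \emph{Deformation of homeomorphisms on stratified sets}, Comment. Math. Helv. 47 (1972), 123--163.
\bibitem{Wang} J.~Wang, \emph{Fibrations and nilpotent collapsing structure}, arXiv:2611.23726.
\bibitem{Y91} T.~Yamaguchi, \emph{Collapsing and pinching under a lower curvature bound}, Ann. of Math. 133 (1991), 317--357.
\bibitem{Y96} T.~Yamaguchi, \emph{A convergence theorem in the geometry of Alexandrov spaces}, S\'emin. Congr. 1, Soc. Math. France, 1996, 601--642.
\bibitem{Y12} T.~Yamaguchi, \emph{Collapsing and essential coverings}, arXiv:1205.0441.
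\bibitem{ZZ} H.-C.~Zhang, X.-P.~Zhu, \emph{Ricci curvature on Alexandrov spaces and rigidity theorems}, Comm. Anal. Geom. 18 (2010), 503--553.
\end{thebibliography}
\end{document}
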